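\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\let\L\relax
\newcommand{\L}{\mathrm{L}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Mu}{\mathfrak{M}}
\newcommand{\VN}{\mathrm{VN}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ov}{\overset}
\newcommand{\df}{\overset{\mathrm{def}}{=}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Bnorm}[1]{\Big\|#1\Big\|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
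\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bfseries Comparison of commuting markovian semigroups\\ and quotients of negative definite kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if two negative definite kernels satisfy $|\varphi| \leq |\psi|$, then $\varphi/\psi$ is a completely bounded Schur multiplier on the Schatten class $S^p$ for every $1<p<\infty$, with a bound depending only on $p$. The same holds for Fourier multipliers on discrete groups and on $\R^n$. The bound is polynomial in $\max\{p,p'\}$ when $\psi$ is real. For real symbols on $\R^n$ it is linear, which is the optimal order. The main tool is the Brownian dilation of markovian semigroups of multipliers. It follows that inclusions between the $\L^p$-domains of L\'evy generators, and between the Bessel potential spaces of Farkas, Jacob and Schilling, are determined by the size of the symbols alone. We also show that the operator Lipschitz estimates of Potapov and Sukochev hold for commuting tuples with constants independent of the number of variables.
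\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec-intro}

Many problems in harmonic analysis and perturbation theory ask for the $\L^p$-version of an inequality which is evident on $\L^2$. The passage from $\L^2$ to $\L^p$ usually requires some smoothness of a symbol or of a kernel. We show that no smoothness is needed when the inequality compares the generators of two commuting markovian semigroups.

Fix $1<p<\infty$ and put $p^* \df \max\{p,\frac{p}{p-1}\}$. Let $\varphi,\psi \colon \R^n \to \C$ be continuous negative definite functions, so that $-\varphi(D)$ and $-\psi(D)$ generate L\'evy processes. The comparison problem asks whether
\begin{equation}
\label{problem}
|\varphi| \leq |\psi| \quad \text{implies} \quad \norm{\varphi(D)u}_{\L^p(\R^n)} \leq C_p \norm{\psi(D)u}_{\L^p(\R^n)}.
\end{equation}
Its inhomogeneous form arises in the theory of the Bessel potential spaces $H_p^{\psi,s}$ of Farkas, Jacob and Schilling \cite{FJS01}. For real symbols, they characterize the inclusion $H_p^{\psi,s} \subset H_p^{\varphi,s}$ by a multiplier condition, which forces $1+\varphi \leq c(1+\psi)$. To our knowledge, the converse has remained open for $p \neq 2$. Such symbols need be neither differentiable nor approximately homogeneous, so the classical multiplier theorems do not apply. Ba\~nuelos and Bogdan \cite{BaB07} obtained the inequality in \eqref{problem} for symmetric processes, with $C_p=p^*-1$, under the much stronger assumption that one \textit{L\'evy measure} dominates the other. See also \cite{BBB11}. The results we know which allow mutually singular L\'evy measures assume stability or a scaling condition, as in \cite{Zha13} and \cite{MiP19}.

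The same question makes sense for negative definite kernels on a set, with Schur multipliers on Schatten classes in place of Fourier multipliers. There it contains Krein's problem on Lipschitz functions. Indeed, if $f \colon \R^n \to \R$ is $1$-Lipschitz, then $\varphi(x,y)=\ii(f(x)-f(y))$ and $\psi(x,y)=|x-y|$ are negative definite and $|\varphi| \leq \psi$. For $n=1$, the boundedness of the multiplier $\varphi/\psi$ is equivalent, through the triangular truncation, to the theorem of Potapov and Sukochev \cite{PoS11}. Their Lipschitz estimate was extended to commuting $n$-tuples in \cite{KPSS12}. Constants of the form $c(n)p^*$ and endpoint estimates were obtained in \cite{CMPS14} and \cite{CSZ18}, and another approach is given by \cite{CGPT23}. All these bounds depend on $n$. Dimension-free bounds are known for Riesz transforms, which correspond to linear $f$, by \cite{JMP18}, \cite{ArK22} and \cite{GPPR24}. We refer to \cite{Par25} for a survey.

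Our first main result (Theorem \ref{Th-comparison}) concerns two commuting markovian semigroups $(\e^{-tA})_{t \geq 0}$ and $(\e^{-tB})_{t \geq 0}$ on a finite von Neumann algebra. If the first is symmetric and has a reversed Markov dilation, and if $\norm{Bx}_2 \leq \norm{Ax}_2$, then
$$
\norm{BA^{-1}}_{\L^p \to \L^p} \leq C(p^*)^4
$$
with an absolute constant $C$. The second semigroup need not be symmetric. It need not have any dilation either, a situation which does occur for Schur multipliers by \cite{HaM11}. For two symmetric semigroups on a probability space, we improve the bound to the optimal order $Cp^*$ (Theorem \ref{Th-commutative}).

Our second main result (Theorem \ref{Th-quotient}) solves the comparison problem for arbitrary complex $\varphi$ and $\psi$, on every set and on every discrete group. This gives \eqref{problem} and the characterization of the inclusions between the spaces $H_p^{\psi,s}$. It also removes the dimension from Krein's problem (Theorem \ref{Th-Lipschitz}). For instance, let $a$ and $b$ be two $n$-tuples of commuting bounded selfadjoint operators and let $F \colon \R^n \to \R^m$ be $1$-Lipschitz. Then for $p \geq 2$
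\begin{equation}
\label{intro-Lip}
\Bnorm{\Big(\sum_{j=1}^m \big(F_j(a)-F_j(b)\big)^2\Big)^{\frac12}}_{p}
\leq Cp^7\, \Bnorm{\Big(\sum_{i=1}^n (a_i-b_i)^2\Big)^{\frac12}}_{p},
\end{equation}
where $C$ depends on neither $n$ nor $m$. We do not claim that the exponents $4$ and $7$ are optimal.

The starting point is the idea of Arhancet \cite{Arh19}. He writes a real negative definite kernel as $\norm{\alpha_x-\alpha_y}^2$ and conjugates by the random diagonal unitaries $\e^{\sqrt{2}\ii \W_t(\alpha_x)}$, where $\W$ is a Brownian motion. This turns the semigroup of Schur multipliers into a martingale, and the dimension of the Hilbert space never enters. We apply this construction to the denominator only, and then transfer the martingale inequalities to the numerator. For this, we show that $tB\e^{-tA}$ almost commutes with the square root of a positive martingale. The errors are paid for by the increments of that martingale, whose sum telescopes. The resulting estimate has a conditional term and a diagonal term, as in the Burkholder inequality of \cite{JuX03}. A shorter argument, which applies to real kernels but gives at best exponential growth in $p^*$, is indicated in Remark \ref{Rem-soft}.

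\paragraph{Structure of the paper} Section \ref{sec-prelim} fixes the notation and lists the known inequalities that we use. Section \ref{sec-dilation} recalls the Brownian dilation and derives three consequences. In Section \ref{sec-complements}, we estimate a single Markov operator in terms of the energy of another one. The comparison theorem is proved in Section \ref{sec-comparison} and its commutative refinement in Section \ref{sec-commutative}. Section \ref{sec-quotients} treats quotients of negative definite kernels. Section \ref{sec-applications} contains the applications to L\'evy generators and to operator Lipschitz functions.

\section{Preliminaries}
\label{sec-prelim}

The letter $C$ denotes an absolute constant which may change from line to line. A quotient is defined to be $0$ where its denominator vanishes. Unless otherwise stated, a von Neumann algebra $M$ carries a normal faithful finite trace $\tau$, and $\la x,y\ra \df \tau(y^*x)$. For a bounded operator $U$ on $\L^2(M)$, we write $\norm{U}_{p \to p} \leq c$ if $|\la Ux,y\ra| \leq c\norm{x}_p\norm{y}_{p'}$ for all $x,y \in M$. Such a bound is preserved under weak operator limits on $\L^2(M)$. Background on noncommutative $\L^p$-spaces can be found in \cite{PiX03}.

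\paragraph{Markov operators} A Markov operator is a normal unital completely positive trace preserving map $S \colon M \to M$. It is contractive on every $\L^p(M)$, its adjoint on $\L^2(M)$ is a Markov operator, and
\begin{equation}
\label{Kadison}
|S(x)|^2 \leq S(|x|^2), \quad x \in \L^2(M).
\end{equation}
It is symmetric if it is selfadjoint on $\L^2(M)$. A markovian semigroup is a semigroup $(T_t)_{t \geq 0}$ of Markov operators which is strongly continuous on $\L^2(M)$. We write $T_t=\e^{-tA}$, where $A$ acts on $\L^2(M)$.

\paragraph{Negative definite kernels} A kernel $\psi \colon X \times X \to \C$ is negative definite if it is hermitian and $\sum_{x,y} c_x\overline{c_y}\psi(x,y) \leq 0$ for every finitely supported family $(c_x)$ of sum $0$. \textit{We always require in addition that $\psi$ vanishes on the diagonal.} A function $\psi$ on a group is negative definite if the kernel $\psi(g^{-1}h)$ is.

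The following facts are classical, see \cite[Chapter 3]{BCR84}. We have $\Re\psi \geq 0$, and $\e^{-t\psi}$ is positive definite for $t \geq 0$. Negative definite kernels form a convex cone, which is stable under complex conjugation and under $\psi \mapsto \psi^\theta$ for $0<\theta \leq 1$ (principal branch). It contains $1_{x \neq y}$, and $\ii(f(x)-f(y))$ for any real function $f$. Its real elements are the kernels $\norm{\alpha_x-\alpha_y}_H^2$, where $H$ is a real Hilbert space. On a group, the real negative definite functions are the functions $\norm{\beta(g)}_H^2$, where $\beta(gh)=\beta(g)+\sigma_g\beta(h)$ for an orthogonal representation $\sigma$.

\paragraph{Multipliers} Let $M_0$ be an auxiliary finite von Neumann algebra. In the \textit{Schur setting}, $X$ is a finite set, $M=\M_X \ot M_0$, and a kernel $m$ acts by $e_{xy} \ot z \mapsto m(x,y)e_{xy} \ot z$. In the \textit{Fourier setting}, $G$ is a discrete group, $M=\VN(G) \overline{\ot} M_0$, and a bounded function $m$ acts on $\L^2(M)$ by $\lambda_g \ot z \mapsto m(g)\lambda_g \ot z$. In both cases, $\norm{m}_{\Mu^p}$ denotes the supremum over $M_0$ of the norms on $\L^p(M)$. It dominates the completely bounded norm. For a kernel on an infinite set, we also take the supremum over finite subsets. If $\psi$ is negative definite, the multipliers $\e^{-t\psi}$ form a markovian semigroup, which is symmetric when $\psi$ is real.

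\paragraph{Known inequalities} Let $(\E_k)$ be the trace preserving conditional expectations onto a finite monotone sequence of subalgebras. By \cite{PiX97} and \cite{Ran02}, for scalars $|c_k| \leq 1$ and $1<p<\infty$ we have
\begin{equation}
\label{transform}
\Bnorm{\sum_k c_k(\E_k-\E_{k+1})}_{p \to p} \leq Cp^*.
\end{equation}
The dual Doob inequality \cite{Jun02}, \cite{JuX05} says that for positive $z_k$ and $1 \leq q<\infty$
\begin{equation}
\label{Doob}
\Bnorm{\sum_k \E_k(z_k)}_q \leq Cq^2\Bnorm{\sum_k z_k}_q.
\end{equation}
For $p \geq 2$, put $\norm{(x_k)}_{c,p} \df \norm{\sum_k|x_k|^2}_{p/2}^{1/2}$ and $\norm{(x_k)}_{rc,p} \df \max\{\norm{(x_k)}_{c,p},\norm{(x_k^*)}_{c,p}\}$. We have
\begin{equation}
\label{lp-column}
\Big(\sum_k\norm{x_k}_p^p\Big)^{\frac1p} \leq \norm{(x_k)}_{c,p}.
\end{equation}
For independent random signs or standard Gaussian variables $\varepsilon_k$, the noncommutative Khintchine inequality \cite[Section 6]{PiX03} reads
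\begin{equation}
\label{Khintchine}
\norm{(x_k)}_{rc,p} \leq \Big(\E\Bnorm{\sum_k\varepsilon_kx_k}_p^p\Big)^{\frac1p} \leq C\sqrt{p}\,\norm{(x_k)}_{rc,p}.
\end{equation}
Finally, for any real function $f$ on a set and $1<p<\infty$, the triangular truncation theorem \cite[Section 8]{PiX03} gives
\begin{equation}
\label{triangular}
\norm{\sgn(f(x)-f(y))}_{\Mu^p} \leq Cp^*.
\end{equation}

\section{Reversed Markov dilations}
\label{sec-dilation}

We only need the following part of the property considered in \cite[Theorem 6.2]{Arh19}.

\begin{defi}
A symmetric markovian semigroup $(T_t)_{t \geq 0}$ on $M$ has a reversed Markov dilation if there are a finite von Neumann algebra $N$, a decreasing family of von Neumann subalgebras $N_t$ with trace preserving conditional expectations $\E_t$, and normal unital trace preserving $*$-homomorphisms $\pi_t \colon M \to N_t$ such that
\begin{equation}
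\label{dilation}
\E_t\pi_0=\pi_tT_t, \quad t \geq 0.
\end{equation}
\end{defi}

The next construction is that of \cite{Arh19} in the Schur setting and of \cite{Arh20} in the Fourier setting. Dilations in discrete time were obtained earlier by Ricard \cite{Ric08}. We write out the reversed filtration, since this is the form we use.

\begin{prop}
\label{Prop-Brownian}
In the Schur setting and in the Fourier setting, the semigroup of multipliers $\e^{-t\psi}$ has a reversed Markov dilation whenever $\psi$ is real and negative definite.
\end{prop}

\begin{proof}
Let $H$ be the Hilbert space associated with $\psi$, and let $\W$ be an isonormal process over $\L^2(\R^+,H)$ on a probability space $\Omega$ whose $\sigma$-algebra it generates. Put $\W_t(h) \df \W(1_{[0,t]} \ot h)$. Let $\mathscr{G}_t$ be generated by the variables $\W(k)$ with $k$ supported in $[t,\infty)$. The variables $\W_t(h)$ are independent of $\mathscr{G}_t$, and $\E\,\e^{\pm\sqrt2\ii\W_t(h)}=\e^{-t\norm{h}^2}$.

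In the Schur setting, let $N \df \L^\infty(\Omega) \overline{\ot} M$ and $V_t \df \sum_x \e^{\sqrt2\ii\W_t(\alpha_x)} \ot e_{xx} \ot 1$. Define
$$
\pi_t(z) \df V_t(1 \ot z)V_t^*, \qquad N_t \df V_t\big(\L^\infty(\mathscr{G}_t) \overline{\ot} M\big)V_t^*.
$$
For $s \geq t$, the unitary $V_t^*V_s$ belongs to $\L^\infty(\mathscr{G}_t) \overline{\ot} M$, so $N_s \subset N_t$. By independence,
$$
\E_t\pi_0(z)=V_t\,\E\big(V_t^*(1 \ot z)V_t \,\big|\, \mathscr{G}_t\big)V_t^*=\pi_t(T_tz).
$$

In the Fourier setting, it suffices to treat $M_0=\C$ and to tensorize. The group $G$ acts on $\L^\infty(\Omega)$ by second quantization of $\Id \ot \sigma$, and preserves each $\L^\infty(\mathscr{G}_t)$. Let $N \df \L^\infty(\Omega) \rtimes G$. By the cocycle identity, $\pi_t(\lambda_g) \df \e^{\sqrt2\ii\W_t(\beta(g))}\lambda_g$ defines a trace preserving embedding of $\VN(G)$. The elements $F\pi_t(\lambda_h)$, with $F \in \L^\infty(\mathscr{G}_t)$ and $h \in G$, span a $*$-algebra. Its weak* closure $N_t$ decreases with $t$. Again by independence,
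$$
\la \pi_0(\lambda_g),F\pi_t(\lambda_h)\ra=\delta_{g,h}\,\e^{-t\psi(g)}\,\E\overline{F}=\la \pi_t(T_t\lambda_g),F\pi_t(\lambda_h)\ra,
$$
which is \eqref{dilation}.
\end{proof}

For a symmetric markovian semigroup, we put $\En_t(x) \df \la(\Id-T_t)x,x\ra$. This quantity increases with $t$. The first two estimates below follow the martingale method of Stein \cite{Ste70}.

\begin{prop}
Suppose that $(T_t)_{t \geq 0}$ has a reversed Markov dilation, and let $(t_k)$ be a finite increasing sequence of positive numbers. For scalars $|c_k| \leq 1$ and positive elements $z_k$, we have
\begin{align}
\label{uncond}
\Bnorm{\sum_k c_k(T_{t_k}-T_{t_{k+1}})}_{p \to p} &\leq Cp^*, && 1<p<\infty,\\
\label{Doob-T}
\Bnorm{\sum_k T_{t_k}(z_k)}_q &\leq Cq^2\Bnorm{\sum_k z_k}_q, && 1 \leq q<\infty.
\end{align}
Moreover, for positive $w \in M$, $t>0$ and $1<r<\infty$,
\begin{equation}
\label{increment}
\En_t(w^{r/2}) \leq r'\big(\norm{w}_r^r-\norm{T_tw}_r^r\big).
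\end{equation}
\end{prop}

\begin{proof}
The adjoint $\pi_0^*$ is positive and contractive on all $\L^p$-spaces, and
$$
\pi_0^*\E_t\pi_0=(\E_t\pi_0)^*(\E_t\pi_0) \ov{\eqref{dilation}}{=} T_{2t}.
$$
So \eqref{uncond} and \eqref{Doob-T} follow from \eqref{transform} and \eqref{Doob}.

For real numbers $\mu,\nu \geq 0$, we claim that
\begin{equation}
\label{Bregman}
\mu^r-\nu^r-r\nu^{r-1}(\mu-\nu) \geq \min\{1,r-1\}\,(\mu^{r/2}-\nu^{r/2})^2.
\end{equation}
We may take $\nu=1$. For $r \geq 2$, this is Bernoulli's inequality $2\mu^{r/2} \geq r\mu-r+2$. For $r \leq 2$, it is the arithmetic-geometric mean inequality $(2-r)\mu^r+2(r-1)\mu^{r/2} \geq r\mu$.

Let $a \df \pi_0(w)$ and $b \df \E_t a=\pi_t(T_tw)$. Left multiplication by $a$ and right multiplication by $b$ commute on $\L^2(N)$. Integrate \eqref{Bregman} against their joint spectral measure at the vector $1$. Since $\tau((a-b)b^{r-1})=0$ and $\min\{1,r-1\} \geq 1/r'$, we get
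$$
r'\big(\norm{w}_r^r-\norm{T_tw}_r^r\big) \geq \norm{a^{r/2}-b^{r/2}}_2^2 \geq \norm{(\Id-\E_t)\pi_0(w^{r/2})}_2^2=\En_{2t}(w^{r/2}).
$$
The second inequality holds because $b^{r/2} \in N_t$. Since $\En_{2t} \geq \En_t$, this proves \eqref{increment}.
\end{proof}

\section{Complements on Markov operators}
\label{sec-complements}

In this section, $T$ is a symmetric Markov operator and $\En(x) \df \la(\Id-T)x,x\ra$. We say that a Markov operator $S$ is \textit{dominated} by $T$ if
\begin{equation}
\label{dominated}
|\la(\Id-S)x,x\ra| \leq 3\En(x), \quad x \in \L^2(M).
\end{equation}
If $\xi=u|\xi|$ is the polar decomposition of $\xi \in M$ and $\Re z>0$, we put $\xi^{\la z\ra} \df u|\xi|^z$.

Part 1 of the next lemma is an inequality of Stroock--Varopoulos type. Its reduction to two points follows the proofs of analyticity of Liskevich and Perelmuter \cite{LiP95} and of Kriegler \cite{Kri11}.

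\begin{lemma}
\label{Lemma-energy}
Let $\xi \in M$ and $0 \leq \vartheta<1$.
\begin{enumerate}
\item We have $\Re\la(\Id-T)\xi^{\la1-\vartheta\ra},\xi^{\la1+\vartheta\ra}\ra \geq (1-\vartheta^2)\En(\xi)$.
\item For $y \in \R$, we have $\En(\xi^{\la1+\ii y\ra}) \leq (1+|y|)^2\En(\xi)$.
\item If $S$ is dominated by $T$, then $|\la(\Id-S)\xi^{\la1-\vartheta\ra},\xi^{\la1+\vartheta\ra}\ra| \leq C_0\En(\xi)$, where $C_0 \geq 1$ is an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Approximate $|\xi|$ uniformly by step functions of itself. We may then assume that $\xi=\sum_i\mu_iu_i$ is a finite sum with $\mu_i>0$. Here the $u_i$ are partial isometries, the projections $l_i \df u_iu_i^*$ are pairwise orthogonal, and so are the projections $r_i \df u_i^*u_i$.

For $|\omega|=1$, the matrix $P_i(\omega) \df \left[\begin{smallmatrix} l_i & \omega u_i\\ \overline{\omega}u_i^* & r_i\end{smallmatrix}\right]$ is positive. So for any Markov operator $R$, the product $P_j(1)(\Id \ot R)(P_i(\omega))$ has nonnegative trace. Optimizing in $\omega$ gives
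$$
2|\la Ru_i,u_j\ra| \leq \tau(l_jR(l_i))+\tau(r_jR(r_i)).
$$
Since $R$ is unital and trace preserving, it follows that
\begin{equation}
\label{row-sums}
\sum_j|\la Ru_i,u_j\ra| \leq \tau(r_i), \qquad \sum_i|\la Ru_i,u_j\ra| \leq \tau(r_j).
\end{equation}
The matrix $[\la Tu_i,u_j\ra]$ is hermitian. Write its entries as $c_{ij}\omega_{ij}$, with $c_{ij}=c_{ji} \geq 0$, $|\omega_{ij}|=1$ and $\omega_{ji}=\overline{\omega_{ij}}$. Then $d_i \df \tau(r_i)-\sum_jc_{ij} \geq 0$. For complex numbers $f_i,g_i$, expanding the right-hand side shows that
\begin{equation}
\label{two-point}
\Big\la(\Id-T)\sum_if_iu_i,\sum_ig_iu_i\Big\ra
=\sum_id_if_i\overline{g_i}+\frac12\sum_{i,j}c_{ij}(\omega_{ij}f_i-f_j)\overline{(\omega_{ij}g_i-g_j)}.
\end{equation}

1. For $\mu,\nu>0$ and $|\omega|=1$, the real part of $(\omega\mu^{1-\vartheta}-\nu^{1-\vartheta})\overline{(\omega\mu^{1+\vartheta}-\nu^{1+\vartheta})}$ equals
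$$
(\mu^{1-\vartheta}-\nu^{1-\vartheta})(\mu^{1+\vartheta}-\nu^{1+\vartheta})+(1-\Re\omega)(\mu^{1-\vartheta}\nu^{1+\vartheta}+\mu^{1+\vartheta}\nu^{1-\vartheta}).
$$
The first term is $(1-\vartheta^2)\int_\nu^\mu t^{-\vartheta}\dd t\int_\nu^\mu t^{\vartheta}\dd t$, which is at least $(1-\vartheta^2)(\mu-\nu)^2$ by the Cauchy--Schwarz inequality. The second is at least $2(1-\Re\omega)\mu\nu$. So the sum is at least $(1-\vartheta^2)|\omega\mu-\nu|^2$, and we apply \eqref{two-point}.

2. The map $\zeta \mapsto \zeta|\zeta|^{\ii y}$ is $(1+|y|)$-Lipschitz on $\C$, preserves the modulus and commutes with rotations. We apply \eqref{two-point} again.

3. Put $s_{ij} \df |\la Su_i,u_j\ra|$. We have
\begin{equation}
\label{jumps}
\frac12\sum_{i,j}s_{ij}(\mu_i-\mu_j)^2
\ov{\eqref{row-sums}}{\leq} \sum_i\tau(r_i)\mu_i^2-\sum_{i,j}s_{ij}\mu_i\mu_j
\leq \Re\la(\Id-S)\xi,\xi\ra \ov{\eqref{dominated}}{\leq} 3\En(\xi).
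\end{equation}
For a function $g \colon \R \to \C$, define
$$
\Lambda(g) \df \sum_{i,j}\la(\Id-S)u_i,u_j\ra\,\mu_i\mu_j\,g\Big(\log\frac{\mu_j}{\mu_i}\Big).
$$
We must estimate $\Lambda(g)$ for $g(\sigma)=\e^{\vartheta\sigma}$. Fix a smooth function $0 \leq \chi \leq 1$ with compact support, equal to $1$ on $[-1,1]$. By \eqref{dominated} and part 2,
$$
|\Lambda(\sigma \mapsto \e^{-\ii y\sigma})|=|\la(\Id-S)\xi^{\la1+\ii y\ra},\xi^{\la1+\ii y\ra}\ra| \leq 3(1+|y|)^2\En(\xi).
$$
The functions $\chi g$, for $0 \leq \vartheta \leq 1$, form a bounded subset of the Schwartz class. So Fourier inversion gives $|\Lambda(\chi g)| \leq C\En(\xi)$.

Only pairs with $|\log(\mu_j/\mu_i)| \geq 1$ contribute to $\Lambda((1-\chi)g)$. For these pairs, $i \neq j$ and
$$
\mu_i^{1-\vartheta}\mu_j^{1+\vartheta} \leq \max\{\mu_i,\mu_j\}^2 \leq 3(\mu_i-\mu_j)^2.
$$
Hence $|\Lambda((1-\chi)g)| \leq 18\En(\xi)$ by \eqref{jumps}.
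\end{proof}

For a semigroup with a dilation, we have $T_t(xv)-T_t(x)v=\pi_t^*\big(\pi_0(x)(\pi_0(v)-\pi_t(v))\big)$. So the commutator with $v$ is controlled by an increment of the process $\pi_t(v)$. The next lemma gives a similar control for every dominated operator.

\begin{lemma}
\label{Lemma-comm-Markov}
Let $2<p<\infty$ and $\vartheta \df 1-\frac2p$. If $S$ is dominated by $T$ and $\xi \in M$ is positive and invertible, then
$$
\norm{S(x\xi^\vartheta)-S(x)\xi^\vartheta}_2 \leq 10\,\En(\xi)^{\vartheta/2}\norm{x}_p, \quad x \in \L^p(M).
$$
\end{lemma}

\begin{proof}
Represent $M$ on $\L^2(M)$ and take a Stinespring representation $S(\cdot)=V^*\rho(\cdot)V$, with $V$ an isometry. For $x,\eta \in M$, we have $S(x\eta)-S(x)\eta=V^*\rho(x)(\rho(\eta)V-V\eta)$. Evaluating at the vector $1$, we obtain
\begin{equation}
\label{Stinespring}
\norm{S(x\eta)-S(x)\eta}_2^2 \leq \norm{x}_\infty^2\,2\Re\la(\Id-S)\eta,\eta\ra \ov{\eqref{dominated}}{\leq} 6\norm{x}_\infty^2\En(\eta).
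\end{equation}
Consider the bounded analytic family $\Phi_z(x) \df (1+z)^{-1}(S(x\xi^z)-S(x)\xi^z)$ on the strip $0 \leq \Re z \leq 1$. For $\Re z=0$, its norm from $\L^2(M)$ to $\L^2(M)$ is at most $2$. For $\Re z=1$, its norm from $M$ to $\L^2(M)$ is at most $2(6\En(\xi))^{1/2}$, by \eqref{Stinespring} and part 2 of Lemma \ref{Lemma-energy}. By Stein's interpolation theorem, $\Phi_\vartheta$ has norm at most $2(6\En(\xi))^{\vartheta/2}$ from $\L^p(M)$ to $\L^2(M)$. It remains to note that $4\sqrt6 \leq 10$.
\end{proof}

\section{Comparison of commuting markovian semigroups}
\label{sec-comparison}

Throughout this section, $T_t=\e^{-tA}$ is a symmetric markovian semigroup on $M$, and $S_t=\e^{-tB}$ is a markovian semigroup on $M$ such that
\begin{equation}
\label{hyp}
S_sT_t=T_tS_s \ \ (s,t \geq 0), \qquad \dom A \subset \dom B, \qquad \norm{Bx}_2 \leq \norm{Ax}_2 \ \ (x \in \dom A).
\end{equation}
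There is a unique contraction $Q$ on $\L^2(M)$ which vanishes on $\ker A$ and satisfies $QAx=Bx$ for $x \in \dom A$. We also denote it by $BA^{-1}$. It commutes with both semigroups, hence with the spectral projections of $A$. We put
$$
K_t \df tBT_t=Q\,tA\e^{-tA}, \quad t>0.
$$
These operators are contractions on $\L^2(M)$ and commute with the involution of $M$.

For $x \in \dom A$ and $h>0$, we have
\begin{equation}
\label{Duhamel}
(\Id-S_h)x=\int_0^hS_sQAx\dd s.
\end{equation}
Use this formula on the spectral subspace of $A$ for $[0,2/h]$, and the bound $\norm{\Id-S_h}_{2 \to 2} \leq 2$ on its complement. We see that $\Id-S_h$ is the product of $\min\{hA,2\}$ and of a contraction commuting with $A$. Since $\min\{y,2\} \leq 3(1-\e^{-y})$ for $y \geq 0$, we conclude that
\begin{equation}
\label{all-dominated}
\text{$S_h$ and $T_h$ are dominated by $T_t$ whenever $0<h \leq t$.}
\end{equation}

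We begin with an estimate at a single scale.

\begin{lemma}
\label{Lemma-scale}
For $2 \leq p<\infty$ and $t>0$, we have $\norm{K_t}_{p \to p} \leq C_0p$.
\end{lemma}

\begin{proof}
For $h>0$, let $A_h \df (\Id-T_h)/h$ and $B_h \df (\Id-S_h)/h$. Given $x \in M$, apply Lemma \ref{Lemma-energy} to $T_h$, $S_h$, $\xi \df x^{\la p/2\ra}$ and $\vartheta \df 1-\frac2p$. Since $1-\vartheta^2 \geq \frac1p$, for every complex number $z$ with $|z| \leq (C_0p)^{-1}$ we have
$$
\Re\la(A_h+zB_h)x,x^{\la p-1\ra}\ra \geq \Big(\frac1p-C_0|z|\Big)\la A_h\xi,\xi\ra \geq 0.
$$
Along the curve $x(t) \df \e^{-t(A_h+zB_h)}x$ in $M$, the derivative of $\norm{x(t)}_p^p$ is $p\Re\la x'(t),x(t)^{\la p-1\ra}\ra \leq 0$. Hence $\e^{-t(A_h+zB_h)}$ is a contraction on $\L^p(M)$ for these $z$. As $A_h$ and $B_h$ commute, Cauchy's estimate for the derivative at $z=0$ gives
$$
\norm{t\e^{-tA_h}B_h}_{p \to p} \leq C_0p.
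$$
In particular, these operators are uniformly bounded on $\L^2(M)$. When $h \to 0$, they converge to $K_t$ on $\dom A$, hence strongly on $\L^2(M)$.
\end{proof}

The operator $K_t$ is not a bounded combination of Markov operators in general. It nevertheless inherits their commutator estimate.

\begin{lemma}
\label{Lemma-comm}
Let $2<p<\infty$, $\vartheta \df 1-\frac2p$ and $t>0$. If $\xi \in M$ is positive and invertible, then
$$
\norm{K_t(x\xi^\vartheta)-K_t(x)\xi^\vartheta}_2 \leq Cp\,\En_t(\xi)^{\vartheta/2}\norm{x}_p, \quad x \in \L^p(M).
$$
\end{lemma}

\begin{proof}
Put $v \df \xi^\vartheta$, $\kappa \df C_0p$ and $\delta \df 10\En_t(\xi)^{\vartheta/2}$. For an operator $U$ which is bounded on $\L^2(M)$ and on $\L^p(M)$, let
$$
c(U) \df \sup_{\norm{x}_p \leq 1}\norm{U(xv)-U(x)v}_2.
$$
This seminorm vanishes on $\Id$ and satisfies the Leibniz inequality
\begin{equation}
\label{Leibniz}
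c(UV) \leq \norm{U}_{2 \to 2}\,c(V)+c(U)\norm{V}_{p \to p}.
\end{equation}
By \eqref{all-dominated} and Lemma \ref{Lemma-comm-Markov}, we have $c(S_h) \leq \delta$ and $c(T_h) \leq \delta$ for $h \leq t$. By Lemma \ref{Lemma-scale}, the number $\Gamma \df \sup_{0<h \leq t}c(K_h)$ is finite.

Let $0<h \leq t/2$ and $0<\eta \leq 1$. The range of $T_{2h}$ is contained in $\dom A^2 \subset \dom B^2$. So Taylor's formula for $S_{\eta h}$ gives
$$
K_{2h}=\frac2\eta(\Id-S_{\eta h})T_{2h}+2\eta K_h^2R, \quad \text{where} \quad R \df \int_0^1(1-s)S_{s\eta h}\dd s.
$$
We have $\norm{R}_{p \to p} \leq \frac12$ and $c(R) \leq \frac\delta2$. From \eqref{Leibniz}, we get successively
$$
c\big((\Id-S_{\eta h})T_{2h}\big) \leq 3\delta, \qquad c(K_h^2) \leq (1+\kappa)\Gamma, \qquad c(K_h^2R) \leq \frac\delta2+\frac{1+\kappa}{2}\Gamma.
$$
Taking the supremum over $h$, we obtain
$$
\Gamma \leq \Big(\frac6\eta+\eta\Big)\delta+\eta(1+\kappa)\Gamma.
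$$
The choice $\eta=(2+2\kappa)^{-1}$ yields $\Gamma \leq 50\kappa\delta$.
\end{proof}

The dilation now allows us to sum over the scales.

\begin{prop}
\label{Prop-column}
Suppose that $(T_t)_{t \geq 0}$ has a reversed Markov dilation. Let $2<p<\infty$, $t_0>0$ and $t_k \df 2^kt_0$. For any $x_0,\ldots,x_n \in \L^p(M)$, we have
$$
\norm{(K_{2t_k}x_k)}_{rc,p} \leq Cp^{3/2}\norm{(x_k)}_{rc,p}.
$$
\end{prop}

\begin{proof}
By taking adjoints, it suffices to treat the column norms. Let $\vartheta \df 1-\frac2p$ and $r \df \frac1\vartheta$, so that $r'=\frac p2$. Take a positive invertible $w \in M$ with $\norm{w}_r \leq 1$, and put
$$
w_k \df T_{t_k}w, \qquad \xi_k \df w_k^{r/2}, \qquad v_k \df \xi_k^\vartheta=w_k^{1/2}, \qquad e_k \df \En_{t_k}(\xi_k).
$$
Since $T_{t_k}w_k=w_{k+1}$, we have
\begin{equation}
\label{telescope}
\sum_ke_k \ov{\eqref{increment}}{\leq} \frac p2\sum_k\big(\norm{w_k}_r^r-\norm{w_{k+1}}_r^r\big) \leq p.
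\end{equation}
The identity $K_{2t}=2T_tK_t$ and the symmetry of $T_t$ give
$$
\tau\big(w|K_{2t_k}x_k|^2\big) \ov{\eqref{Kadison}}{\leq} 4\tau\big(w_k|K_{t_k}x_k|^2\big)=4\norm{K_{t_k}(x_k)v_k}_2^2.
$$
As $K_{t_k}$ is a contraction on $\L^2(M)$, Lemma \ref{Lemma-comm} shows that
$$
\norm{K_{t_k}(x_k)v_k}_2 \leq \norm{x_kv_k}_2+Cp\,e_k^{\vartheta/2}\norm{x_k}_p.
$$
For the first term, we have
$$
\sum_k\norm{x_kv_k}_2^2=\tau\Big(w\sum_kT_{t_k}(|x_k|^2)\Big) \ov{\eqref{Doob-T}}{\leq} Cp^2\norm{(x_k)}_{c,p}^2.
$$
For the second, H\"older's inequality gives
$$
\sum_ke_k^\vartheta\norm{x_k}_p^2 \leq \Big(\sum_ke_k\Big)^\vartheta\Big(\sum_k\norm{x_k}_p^p\Big)^{\frac2p} \ov{\eqref{telescope}\eqref{lp-column}}{\leq} p\norm{(x_k)}_{c,p}^2.
$$
Thus $\tau(w\sum_k|K_{2t_k}x_k|^2) \leq Cp^3\norm{(x_k)}_{c,p}^2$. The supremum of the left-hand side over $w$ is $\norm{(K_{2t_k}x_k)}_{c,p}^2$.
\end{proof}

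We can now prove the comparison theorem.

\begin{thm}
\label{Th-comparison}
Let $(\e^{-tA})_{t \geq 0}$ be a symmetric markovian semigroup on a finite von Neumann algebra, with a reversed Markov dilation. Let $(\e^{-tB})_{t \geq 0}$ be any markovian semigroup satisfying \eqref{hyp}. Then
$$
\norm{BA^{-1}}_{p \to p} \leq C(p^*)^4, \quad 1<p<\infty.
$$
\end{thm}

\begin{proof}
Suppose first that $p>2$, and put $\Delta_t \df T_t-T_{2t}$. For $a>0$, we have
$$
\int_0^\infty(\e^{-ta}-\e^{-2ta})^2\,2ta\,\e^{-2ta}\frac{\dd t}{t}=2\Big(\frac14-\frac25+\frac16\Big)=\frac1{30}.
$$
By the spectral theorem, the following limit holds strongly on $\L^2(M)$:
\begin{equation}
\label{reproducing}
Q=30\lim_{n \to \infty}\int_1^2\sum_{k=-n}^n\Delta_{2^ks}K_{2^{k+1}s}\Delta_{2^ks}\frac{\dd s}{s}.
\end{equation}
Fix $s$ and $n$, and write $t_k \df 2^ks$. For $x,y \in M$ and independent random signs $\varepsilon_k$, we have
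$$
\Big\la\sum_k\Delta_{t_k}K_{2t_k}\Delta_{t_k}x,y\Big\ra=\E\Big\la\sum_k\varepsilon_kK_{2t_k}\Delta_{t_k}x,\sum_k\varepsilon_k\Delta_{t_k}y\Big\ra.
$$
By \eqref{uncond}, the second sum on the right has $\L^{p'}$-norm at most $Cp\norm{y}_{p'}$. For the first one, \eqref{Khintchine} and Proposition \ref{Prop-column} give
$$
\Big(\E\Bnorm{\sum_k\varepsilon_kK_{2t_k}\Delta_{t_k}x}_p^p\Big)^{\frac1p} \leq Cp^2\norm{(\Delta_{t_k}x)}_{rc,p} \ov{\eqref{Khintchine}\eqref{uncond}}{\leq} Cp^3\norm{x}_p.
$$
With \eqref{reproducing}, we obtain $\norm{Q}_{p \to p} \leq Cp^4$.

The case $p=2$ is the hypothesis. For $p<2$, take adjoints in \eqref{Duhamel}. Since $Q$ and the $S_s$ commute with $A$, we get $(\Id-S_h^*)x=\int_0^hS_s^*Q^*Ax\dd s$ for $x \in \dom A$. So the adjoint semigroup also satisfies \eqref{hyp}, and $B^*A^{-1}=Q^*$. We conclude by duality.
\end{proof}

\section{The optimal growth in the commutative case}
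\label{sec-commutative}

On a probability space, the martingale inequalities can be replaced by a single Bellman function. We use that of Nazarov and Treil \cite{NaT97}, with the heat flow method of Carbonaro and Dragi\v{c}evi\'c \cite{CaD17}. The additional point is that a squared \textit{Euclidean} distance fits between the two sides of the usual convexity estimate. This is what allows us to pass from one Dirichlet form to the other.

\begin{lemma}
\label{Lemma-Bellman}
Let $2<p<\infty$ and $q \df p'$. There are a $C^1$ function $\mathcal{B} \colon (0,\infty)^2 \to \R$ and a continuous map $\Phi \colon (0,\infty)^2 \to \R^3$ with the following properties. We have $0 \leq \mathcal{B}(u,v) \leq 2u^p+10pv^q$. For any two points $a_i=(u_i,v_i)$,
\begin{equation}
\label{sandwich}
|u_1-u_2|\,|v_1-v_2| \leq 4|\Phi(a_1)-\Phi(a_2)|^2 \leq 8\big(\nabla\mathcal{B}(a_1)-\nabla\mathcal{B}(a_2)\big) \cdot (a_1-a_2).
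\end{equation}
\end{lemma}

\begin{proof}
Put $\mathcal{B}(u,v) \df u^p+10(p-1)v^q+H(u,v)$, where
$$
H(u,v) \df \begin{cases} u^2v^{2-q} & \text{if } u \leq v^{q-1},\\ \frac2pu^p+(\frac2q-1)v^q & \text{if } u \geq v^{q-1}.\end{cases}
$$
The two expressions and their gradients agree on the curve $u=v^{q-1}$, and $0 \leq H \leq u^p+v^q$. Put $\Phi \df (U,V,Z)$, where $U \df u^{p/2}$, $V \df v^{q/2}$ and $Z \df \min\{uv^{1-q/2},V\}$.

We compute derivatives in a direction $(h,k)$. The second derivative of $u^p$ is at least $|\mathrm{d}U|^2$. That of $10(p-1)v^q$ is at least $10v^{q-2}k^2$, and $|\mathrm{d}V|^2 \leq v^{q-2}k^2$. Where $u>v^{q-1}$, we have $\mathrm{d}^2H \geq 0$ and $Z=V$. Where $u<v^{q-1}$, we have
$$
\mathrm{d}^2H \geq 2v^{2-q}h^2-4|hk|-v^{q-2}k^2 \geq v^{2-q}h^2-5v^{q-2}k^2, \qquad |\mathrm{d}Z|^2 \leq 2v^{2-q}h^2+v^{q-2}k^2.
$$
In both regions, $|\mathrm{d}\Phi|^2 \leq 2\,\mathrm{d}^2\mathcal{B}$. The maps $\Phi$ and $\nabla\mathcal{B}$ are locally Lipschitz, and a segment meets the curve in at most two points. Integration along $[a_1,a_2]$ and the Cauchy--Schwarz inequality give the second inequality of \eqref{sandwich}.

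For the first, put $\beta \df \frac2p$ and $d \df |\Phi(a_1)-\Phi(a_2)|$. Then $u=U^\beta$, $v=V^{2-\beta}$ and $Z=\zeta(U,V)$, where $\zeta(U,V) \df \min\{U^\beta V^{1-\beta},V\}$. We may assume that $V_1 \geq V_2$, so that $|v_1-v_2| \leq 2V_1^{1-\beta}d$. Write
$$
U^\beta V_1^{1-\beta}=\zeta(U,V_1)+(U^\beta V_1^{1-\beta}-V_1)_+.
$$
The last term is $1$-Lipschitz in $U$, and $\zeta$ is $1$-Lipschitz in its second variable. Consequently
$$
V_1^{1-\beta}|u_1-u_2| \leq |Z_1-Z_2|+|V_1-V_2|+|U_1-U_2| \leq 2d.
$$
Multiplying the two estimates finishes the proof.
\end{proof}

\begin{thm}
\label{Th-commutative}
Let $(\e^{-tA})_{t \geq 0}$ and $(\e^{-tB})_{t \geq 0}$ be symmetric markovian semigroups on a probability space which satisfy \eqref{hyp}. Then $\norm{BA^{-1}}_{p \to p} \leq Cp^*$ for $1<p<\infty$.
\end{thm}

\begin{proof}
The joint spectral measure of $(A,B)$ is carried by $\{(a,b) : 0 \leq b \leq a\}$. In particular, $BA^{-1}$ is selfadjoint and we may suppose $p>2$. With the notation of Lemma \ref{Lemma-scale}, we have $0 \leq B_h \leq A_h$, and $B_hA_h^{-1} \to BA^{-1}$ strongly as $h \to 0$.

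Let $R$ be a symmetric Markov operator. If real functions $u,v$ take the values $u_i,v_i$ on the sets $E_i$ of a finite partition, then
$$
\la(\Id-R)u,v\ra=\frac12\sum_{i,j}\la R1_{E_i},1_{E_j}\ra(u_i-u_j)(v_i-v_j),
$$
and the coefficients are nonnegative. For strictly positive simple functions $u,v$, write $\Phi_l=\Phi_l(u,v)$. From \eqref{sandwich}, we obtain
$$
|\la B_hu,v\ra| \leq 4\sum_{l=1}^3\la B_h\Phi_l,\Phi_l\ra \leq 4\sum_{l=1}^3\la A_h\Phi_l,\Phi_l\ra
\leq 8\big(\la A_hu,\partial_1\mathcal{B}(u,v)\ra+\la A_hv,\partial_2\mathcal{B}(u,v)\ra\big).
$$
By uniform approximation, this holds for all positive functions bounded away from $0$ and $\infty$.

Let $f,g$ be such functions, with $\norm{f}_p=\norm{g}_{p'}=1$. Put $u_t \df \e^{-tA_h}f$ and $v_t \df \e^{-tA_h}g$. At $(u_t,v_t)$, the right-hand side above equals $-8\frac{\mathrm{d}}{\mathrm{d}t}\int\mathcal{B}(u_t,v_t)$. Therefore
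$$
|\la B_hA_h^{-1}f,g\ra|=2\Big|\int_0^\infty\la B_hu_t,v_t\ra\dd t\Big| \leq 16\int\mathcal{B}(f,g) \leq Cp.
$$
Let $h \to 0$. The general case follows by approximation and by splitting complex functions into four positive parts.
\end{proof}

\section{Quotients of negative definite kernels}
\label{sec-quotients}

Here is the solution of the comparison problem.

\begin{thm}
\label{Th-quotient}
Let $\varphi$ and $\psi$ be two negative definite kernels on a set, or two negative definite functions on a discrete group, such that $|\varphi| \leq |\psi|$. Let $1<p<\infty$.
\begin{enumerate}
\item If $\psi$ is real, then $\norm{\varphi/\psi}_{\Mu^p} \leq C(p^*)^4$.
\item In general, $\norm{\varphi/\psi}_{\Mu^p} \leq C_p$, where $C_p$ depends only on $p$.
\end{enumerate}
The same bounds hold for $\varphi^\theta/\psi^\theta$ with $0<\theta \leq 1$.
\end{thm}

\begin{proof}
1. For kernels, we may assume that the set is finite. The semigroups of multipliers $\e^{-t\psi}$ and $\e^{-t\varphi}$ satisfy \eqref{hyp}, and $BA^{-1}$ is the multiplier $\varphi/\psi$. We apply Proposition \ref{Prop-Brownian} and Theorem \ref{Th-comparison}. Denote the resulting bound by $D_p$.

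2. By duality and complex conjugation, we may assume that $p>2$. Let $k \geq 2$ be an integer and put $\rho \df \Re\psi^{1/k}$, which is real and negative definite. Since $|\arg\psi^{1/k}| \leq \frac{\pi}{2k}$, we have $|\varphi^{1/k}| \leq |\psi^{1/k}| \leq 2\rho$. Define
$$
m_1 \df \frac{\varphi^{1/k}}{\rho}, \qquad m_2 \df \frac{\rho-\psi^{1/k}}{\rho}.
$$
By part 1, $\norm{m_1}_{\Mu^p} \leq 2D_p$ and $\norm{m_2}_{\Mu^{2p}} \leq 3D_{2p}$. On the other hand, $|m_2| \leq \tan\frac{\pi}{2k}$. Interpolating between $\L^2$ and $\L^{2p}$, we can choose $k$ depending only on $p$ such that $\norm{m_2}_{\Mu^p} \leq \frac12$. Then
$$
\frac\varphi\psi=\Big(m_1\sum_{j \geq 0}m_2^j\Big)^k
$$
has norm at most $(4D_p)^k$.

For the last assertion, apply the theorem to $\varphi^\theta$ and $\psi^\theta$.
\end{proof}

\begin{remark}
\label{Rem-soft}
When $\varphi$ and $\psi$ are both real, a similar Neumann series leads quickly to a qualitative version of part 1. We only sketch this, as it is not used. The functional calculus of \cite{Arh19}, \cite{Arh20} and the Dore--Venni theorem \cite{DoV87} bound $m_\varepsilon=\varepsilon\varphi/(\psi+\varepsilon\varphi)$ on each $\L^q$, $1<q<\infty$, uniformly in $\varepsilon$. On $\R^n$, one can use \cite{BaB07}, \cite{BBB11} instead. Since $|m_\varepsilon| \leq \varepsilon$, interpolation makes the series $\varphi/\psi=\varepsilon^{-1}\sum_{j \geq 1}m_\varepsilon^j$ converge on $\L^p$. However, $\varepsilon$ has to be at least exponentially small in $p^*$. So this gives neither the polynomial bound nor Theorem \ref{Th-commutative}.
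\end{remark}

\section{Applications to L\'evy generators and operator Lipschitz functions}
\label{sec-applications}

\paragraph{L\'evy generators} By de Leeuw's theorem \cite{dLe65}, a bounded continuous function has the same norm as a Fourier multiplier on $\L^p(\R^n)$ and on $\L^p(\VN(\R^n_{\mathrm{disc}}))$. Here $\R^n_{\mathrm{disc}}$ is $\R^n$ with the discrete topology.

\begin{cor}
\label{Cor-Levy}
Let $\varphi,\psi \colon \R^n \to \C$ be continuous negative definite functions with $|\varphi| \leq |\psi|$, and let $1<p<\infty$. Then $\varphi/\psi$ is a Fourier multiplier on $\L^p(\R^n)$ of norm at most $C_p$. The norm is at most $C(p^*)^4$ if $\psi$ is real, and at most $Cp^*$ if $\varphi$ and $\psi$ are real.
\end{cor}

\begin{proof}
For $\varepsilon>0$, the function $\psi_\varepsilon \df \psi+\varepsilon1_{\xi \neq 0}$ is negative definite on $\R^n_{\mathrm{disc}}$, and $|\varphi| \leq |\psi_\varepsilon|$. The quotient $\varphi/\psi_\varepsilon=\varphi/(\varepsilon+\psi)$ is continuous. Apply Theorem \ref{Th-quotient} or Theorem \ref{Th-commutative}, then de Leeuw's theorem, and let $\varepsilon \to 0$.
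\end{proof}

\begin{remark}
The order $p^*$ cannot be improved. By \cite{GMS10}, the multiplier $(\xi_1^2-\xi_2^2)/|\xi|^2$ has norm $p^*-1$ on $\L^p(\R^2)$. So $\xi_1^2/|\xi|^2$ has norm at least $(p^*-1)/2$.
\end{remark}

For $s>0$, the Bessel potential space $H_p^{\psi,s}$ is the range of the bounded injective operator $(1+\psi(D))^{-s/2}$ on $\L^p(\R^n)$. For $s=2$, it is the $\L^p$-domain of the L\'evy generator.

\begin{cor}
Let $\varphi,\psi \colon \R^n \to \C$ be continuous negative definite functions, $s>0$ and $1<p<\infty$. Then $H_p^{\psi,s} \subset H_p^{\varphi,s}$ if and only if $(1+|\varphi|)/(1+|\psi|)$ is bounded.
\end{cor}

\begin{proof}
By the closed graph theorem, the inclusion holds exactly when $m \df (1+\varphi)^{s/2}/(1+\psi)^{s/2}$ is a Fourier multiplier on $\L^p(\R^n)$. In that case, $m$ is bounded. This is the stated condition, because $\varphi$ and $\psi$ have nonnegative real parts.

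Conversely, suppose that $|1+\varphi| \leq c|1+\psi|$. Choose an integer $k$ with $\theta \df \frac{s}{2k} \leq 1$. Apply Theorem \ref{Th-quotient} on $\R^n_{\mathrm{disc}}$ to $\varphi+1_{\xi \neq 0}$ and $c(\psi+1_{\xi \neq 0})$. The indicator function of the origin is a contractive multiplier on this group, so the continuous function $(1+\varphi)^\theta/(1+\psi)^\theta$ is a multiplier. Use de Leeuw's theorem and take the $k$-th power.
\end{proof}

\paragraph{Operator Lipschitz functions} Apply Theorem \ref{Th-quotient} to the kernels $\ii(f(x)-f(y))$ and $\norm{x-y}^\nu$. This gives the following statement. On the real line, the case $\nu=1$ is due to \cite{PoS11}, and H\"older divided differences were treated in \cite{CGPT23} for a range of exponents depending on $\nu$.

\begin{cor}
Let $X$ be a subset of a Hilbert space and let $0<\nu \leq 1$. If $f \colon X \to \R$ satisfies $|f(x)-f(y)| \leq \norm{x-y}^\nu$, then
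$$
\Bnorm{\frac{f(x)-f(y)}{\norm{x-y}^\nu}}_{\Mu^p} \leq C(p^*)^4, \quad 1<p<\infty.
$$
\end{cor}

From now on, $M$ is equipped with a normal semifinite faithful trace. For a finite family in $\L^p(M)$ and independent standard Gaussian variables $\gamma_i$, we put
$$
\norm{(z_i)}_{\gamma,p} \df \Big(\E\Bnorm{\sum_i\gamma_iz_i}_p^p\Big)^{\frac1p}.
$$
The Gaussian projection $Z \mapsto \sum_i\gamma_i\E(\gamma_iZ)$ has norm at most $C\sqrt{p^*}$ on $\L^p(\Omega,\L^p(M))$. For $p \geq 2$, this follows from \eqref{Khintchine} and Bessel's inequality $\sum_i|\E(\gamma_iZ)|^2 \leq \E|Z|^2$. For $p<2$, it follows by duality.

\begin{thm}
\label{Th-Lipschitz}
Let $a=(a_1,\ldots,a_n)$ and $b=(b_1,\ldots,b_n)$ be two tuples, each consisting of commuting selfadjoint elements of $M$. Let $F \colon \R^n \to \R^m$ be $1$-Lipschitz for the Euclidean norms and let $1<p<\infty$. If $w \in M$ and $a_iw-wb_i \in \L^p(M)$ for all $i$, then $F_j(a)w-wF_j(b) \in \L^p(M)$ for all $j$ and
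$$
\big\|\big(F_j(a)w-wF_j(b)\big)_j\big\|_{\gamma,p} \leq C(p^*)^{13/2}\,\big\|(a_iw-wb_i)_i\big\|_{\gamma,p}.
$$
\end{thm}

\begin{proof}
For $\varepsilon>0$, define
$$
k_{ji}^\varepsilon(x,y) \df \frac{(F_j(x)-F_j(y))(x_i-y_i)}{\varepsilon+|x-y|^2}, \quad x,y \in \R^n.
$$

Suppose first that $a$ and $b$ have finite joint spectra, contained in a finite set $X \subset \R^n$, with spectral projections $p_x$ and $q_y$. For a kernel $k$, put $k(a,b)z \df \sum_{x,y}k(x,y)p_xzq_y$. The map $z \mapsto \sum_{x,y}e_{xy} \ot p_xzq_y$ is an isometry for the $\L^p$-norms, and it intertwines $k(a,b)$ with the Schur multiplier $k$. The corners of finite trace are dense in $\L^p(M)$, so $k(a,b)$ has norm at most $\norm{k}_{\Mu^p}$ on $\L^p(M)$. We claim that for all $z_1,\ldots,z_n \in \L^p(M)$
\begin{equation}
\label{matrix-multiplier}
\Bnorm{\Big(\sum_ik_{ji}^\varepsilon(a,b)z_i\Big)_j}_{\gamma,p} \leq C(p^*)^{13/2}\norm{(z_i)}_{\gamma,p}.
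\end{equation}
To see this, factor the symbol as
$$
k_{ji}^\varepsilon(x,y)=\frac{F_j(x)-F_j(y)}{|F(x)-F(y)|} \cdot \frac{|F(x)-F(y)|}{|x-y|} \cdot \frac{|x-y|^2}{\varepsilon+|x-y|^2} \cdot \frac{x_i-y_i}{|x-y|}.
$$
The second factor has norm at most $C(p^*)^4$ by Theorem \ref{Th-quotient}. The third equals $1-\int_0^\infty\varepsilon\e^{-\varepsilon t}\e^{-t|x-y|^2}\dd t$, so its norm is at most $2$.

The outer factors are Riesz transforms. We treat them by Pisier's method \cite{Pis88}, as in \cite{JMP18} and \cite{ArK22}, using the identity $u/|u|=\sqrt{\pi/2}\;\E(\gamma\sgn(\gamma \cdot u))$ for a standard Gaussian vector $\gamma$. The last factor sends $(z_i)$ to
$$
\sqrt{\pi/2}\;\E\Big(\big[\sgn(\gamma \cdot (x-y))\big](a,b)\sum_i\gamma_iz_i\Big),
$$
whose norm is at most $Cp^*\norm{(z_i)}_{\gamma,p}$ by \eqref{triangular}. The first factor sends $z$ to a family $(z_j')$ such that $\sum_j\gamma_jz_j'$ is the Gaussian projection of
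$$
\gamma \mapsto \sqrt{\pi/2}\,\big[\sgn(\gamma \cdot (F(x)-F(y)))\big](a,b)z.
$$
Hence $\norm{(z_j')}_{\gamma,p} \leq C(p^*)^{3/2}\norm{z}_p$. This proves \eqref{matrix-multiplier}.

We turn to general tuples. A sequence which converges in the norm of $M$ and is bounded in $\L^p(M)$ converges weakly in $\L^p(M)$. So the desired estimate is stable under uniform limits, and after mollification we may assume that $F$ is smooth.

Let $k$ be a smooth function on $\R^n \times \R^n$. On a large ball, write $k(x,y)=\iint g(u,v)\e^{\ii u \cdot x}\e^{\ii v \cdot y}\dd u\dd v$ with $g$ integrable, and put
$$
k(a,b)z \df \iint g(u,v)\,\e^{\ii u \cdot a}z\,\e^{\ii v \cdot b}\dd u\dd v.
$$
This agrees with the previous definition for finite spectra. As an operator on $M$ or on $\L^p(M)$, it depends on $(a,b)$ continuously in norm. Every commuting tuple is a uniform limit of commuting tuples with finite spectrum. Consequently, this calculus is well defined and multiplicative, it sends $f(x)h(y)$ to $z \mapsto f(a)zh(b)$, and \eqref{matrix-multiplier} remains valid.

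Take $z_i \df a_iw-wb_i$. Write $F_j(x)-F_j(y)=\sum_ig_{ji}(x,y)(x_i-y_i)$ with smooth functions $g_{ji}$. Then
$$
F_j(a)w-wF_j(b)-\sum_ik_{ji}^\varepsilon(a,b)z_i=\sum_ig_{ji}(a,b)\,h_i^\varepsilon(a,b)w,
$$
where
$$
h_i^\varepsilon(x,y) \df \frac{\varepsilon(x_i-y_i)}{\varepsilon+|x-y|^2}
=\int_0^\infty\frac{\varepsilon\e^{-\varepsilon t}}{\ii\sqrt{2t}}\,\E\big(\gamma_i\,\e^{\ii\sqrt{2t}\,\gamma \cdot x}\,\e^{-\ii\sqrt{2t}\,\gamma \cdot y}\big)\dd t.
$$
This formula shows that $h_i^\varepsilon(a,b)$ has norm at most $C\sqrt\varepsilon$ on $M$. Hence $\sum_ik_{ji}^\varepsilon(a,b)z_i$ converges in $M$ to $F_j(a)w-wF_j(b)$ as $\varepsilon \to 0$. We conclude with \eqref{matrix-multiplier}.
\end{proof}

For $w=1$ and $p \geq 2$, Theorem \ref{Th-Lipschitz} and \eqref{Khintchine} give \eqref{intro-Lip}. Since the constant is polynomial in $p$, the choice $p=2+\log d$ yields an estimate in operator norm for matrices of size $d$, uniformly in the number of matrices.

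\begin{cor}
Let $a$ and $b$ be two $n$-tuples of commuting hermitian matrices of size $d \geq 2$, and let $F \colon \R^n \to \R^m$ be $1$-Lipschitz. Then
$$
\Bnorm{\sum_{j=1}^m\big(F_j(a)-F_j(b)\big)^2}_\infty^{\frac12} \leq C(\log d)^7\,\Bnorm{\sum_{i=1}^n(a_i-b_i)^2}_\infty^{\frac12}.
$$
\end{cor}

\small
\begin{thebibliography}{CMPS14}

\bibitem[Arh19]{Arh19} C. Arhancet. Dilations of markovian semigroups of measurable Schur multipliers. arXiv preprint, first version October 2019.

\bibitem[Arh20]{Arh20} C. Arhancet. Dilations of markovian semigroups of Fourier multipliers on locally compact groups. Proc. Amer. Math. Soc. 148 (2020). arXiv:1811.05789.

\bibitem[ArK22]{ArK22} C. Arhancet and C. Kriegler. Riesz transforms, Hodge-Dirac operators and functional calculus for multipliers. Lecture Notes in Math. 2304, Springer, 2022.

\bibitem[BaB07]{BaB07} R. Ba\~nuelos and K. Bogdan. L\'evy processes and Fourier multipliers. J. Funct. Anal. 250 (2007).

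\bibitem[BBB11]{BBB11} R. Ba\~nuelos, A. Bielaszewski and K. Bogdan. Fourier multipliers for non-symmetric L\'evy processes. Banach Center Publ. 95 (2011).

\bibitem[BCR84]{BCR84} C. Berg, J. P. R. Christensen and P. Ressel. Harmonic analysis on semigroups. Graduate Texts in Math. 100, Springer, 1984.

\bibitem[CaD17]{CaD17} A. Carbonaro and O. Dragi\v{c}evi\'c. Functional calculus for generators of symmetric contraction semigroups. Duke Math. J. 166 (2017).

\bibitem[CMPS14]{CMPS14} M. Caspers, S. Montgomery-Smith, D. Potapov and F. Sukochev. The best constants for operator Lipschitz functions on Schatten classes. J. Funct. Anal. 267 (2014).

\bibitem[CSZ18]{CSZ18} M. Caspers, F. Sukochev and D. Zanin. Weak type operator Lipschitz and commutator estimates for commuting tuples. Ann. Inst. Fourier 68 (2018).

\bibitem[CGPT23]{CGPT23} J. M. Conde-Alonso, A. M. Gonz\'alez-P\'erez, J. Parcet and E. Tablate. Schur multipliers in Schatten-von Neumann classes. Ann. of Math. 198 (2023). arXiv:2201.05511.

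\bibitem[dLe65]{dLe65} K. de Leeuw. On $L_p$ multipliers. Ann. of Math. 81 (1965).

\bibitem[DoV87]{DoV87} G. Dore and A. Venni. On the closedness of the sum of two closed operators. Math. Z. 196 (1987).

\bibitem[FJS01]{FJS01} W. Farkas, N. Jacob and R. L. Schilling. Function spaces related to continuous negative definite functions: $\psi$-Bessel potential spaces. Dissertationes Math. 393 (2001).

\bibitem[GMS10]{GMS10} S. Geiss, S. Montgomery-Smith and E. Saksman. On singular integral and martingale transforms. Trans. Amer. Math. Soc. 362 (2010).

\bibitem[GPPR24]{GPPR24} A. M. Gonz\'alez-P\'erez, J. Parcet, J. P\'erez Garc\'ia and \'E. Ricard. Riesz-Schur transforms. Preprint, 2024.

\bibitem[HaM11]{HaM11} U. Haagerup and M. Musat. Factorization and dilation problems for completely positive maps on von Neumann algebras. Comm. Math. Phys. 303 (2011).

\bibitem[Jun02]{Jun02} M. Junge. Doob's inequality for non-commutative martingales. J. Reine Angew. Math. 549 (2002).

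\bibitem[JMP18]{JMP18} M. Junge, T. Mei and J. Parcet. Noncommutative Riesz transforms -- dimension free bounds and Fourier multipliers. J. Eur. Math. Soc. 20 (2018).

\bibitem[JuX03]{JuX03} M. Junge and Q. Xu. Noncommutative Burkholder/Rosenthal inequalities. Ann. Probab. 31 (2003).

\bibitem[JuX05]{JuX05} M. Junge and Q. Xu. On the best constants in some non-commutative martingale inequalities. Bull. London Math. Soc. 37 (2005).

\bibitem[KPSS12]{KPSS12} E. Kissin, D. Potapov, V. Shulman and F. Sukochev. Operator smoothness in Schatten norms for functions of several variables: Lipschitz conditions, differentiability and unbounded derivations. Proc. London Math. Soc. 105 (2012).

\bibitem[Kri11]{Kri11} C. Kriegler. Analyticity angle for non-commutative diffusion semigroups. J. London Math. Soc. 83 (2011).

\bibitem[LiP95]{LiP95} V. A. Liskevich and M. A. Perelmuter. Analyticity of submarkovian semigroups. Proc. Amer. Math. Soc. 123 (1995).

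\bibitem[MiP19]{MiP19} R. Mikulevi\v{c}ius and C. Phonsom. On the Cauchy problem for integro-differential equations in the scale of spaces of generalized smoothness. Potential Anal. 50 (2019).

\bibitem[NaT97]{NaT97} F. Nazarov and S. Treil. The hunt for a Bellman function: applications to estimates for singular integral operators and to other classical problems of harmonic analysis. St. Petersburg Math. J. 8 (1997).

\bibitem[Par25]{Par25} J. Parcet. The impact of Schur multipliers in harmonic analysis and operator algebras. arXiv:2510.17732.

\bibitem[Pis88]{Pis88} G. Pisier. Riesz transforms: a simpler analytic proof of P. A. Meyer's inequality. S\'eminaire de Probabilit\'es XXII, Lecture Notes in Math. 1321, Springer, 1988.

\bibitem[PiX97]{PiX97} G. Pisier and Q. Xu. Non-commutative martingale inequalities. Comm. Math. Phys. 189 (1997).

\bibitem[PiX03]{PiX03} G. Pisier and Q. Xu. Non-commutative $L^p$-spaces. Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003.

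\bibitem[PoS11]{PoS11} D. Potapov and F. Sukochev. Operator-Lipschitz functions in Schatten-von Neumann classes. Acta Math. 207 (2011).

\bibitem[Ran02]{Ran02} N. Randrianantoanina. Non-commutative martingale transforms. J. Funct. Anal. 194 (2002).

\bibitem[Ric08]{Ric08} \'E. Ricard. A Markov dilation for self-adjoint Schur multipliers. Proc. Amer. Math. Soc. 136 (2008).

\bibitem[Ste70]{Ste70} E. M. Stein. Topics in harmonic analysis related to the Littlewood-Paley theory. Ann. of Math. Studies 63, Princeton University Press, 1970.

\bibitem[Zha13]{Zha13} X. Zhang. $L^p$-maximal regularity of nonlocal parabolic equations and applications. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).

\end{thebibliography}

\end{document}
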